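# Hadamard manifolds that do not coarsely embed into Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we construct a complete Riemannian metric on $\mathbb R^n$, with sectional curvature at most $-1$, that admits no coarse embedding into Hilbert space. It has infinite asymptotic dimension, and no unbounded increasing function of its distance has negative type. We also construct Hadamard manifolds of bounded curvature and infinite Nagata dimension. The dimension bound is sharp in both results.

## 1. Introduction

A *Hadamard manifold* is a finite-dimensional, complete, simply connected Riemannian manifold with $\sec\le0$. A kernel has *negative type* if it equals $\|f(x)-f(y)\|^2$ for some map $f$ into Hilbert space.

Lyons [Ly] proved that the distance on real hyperbolic space has strong negative type, and asked whether this holds for all Hadamard manifolds. The literal answer is no: the quaternionic hyperbolic plane does not have negative type [FH]. That failure is mild, however, since a power of its distance is comparable to a kernel of negative type [LS].

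The robust form of the question is whether every Hadamard manifold *coarsely embeds* into Hilbert space. This means that there is a map $f$ with
$$\rho_-(d(x,y))\le\|f(x)-f(y)\|\le\rho_+(d(x,y))$$
for nondecreasing functions $\rho_\pm$ tending to infinity.

This is tied to dimension theory. A space has *asymptotic dimension* at most $k$ if for every $s$ it has a cover by sets of diameter at most some $D(s)$, with each $s$-ball meeting at most $k+1$ of them. Requiring $D(s)=cs$ for all $s$, or for all large $s$, defines the *Nagata dimension*, or the *asymptotic Nagata dimension*. A discrete space has *bounded geometry* if its $s$-balls have cardinality bounded in terms of $s$. For such spaces, finite asymptotic dimension implies property A [HR], which implies coarse embeddability into Hilbert space [Yu].

**Previous results.** The following Hadamard manifolds have finite Nagata dimension, and hence coarsely embed into Hilbert space.

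* Those of pinched negative curvature, and the homogeneous ones (Lang–Schlichenmaier [LS]; the pinched case goes back to Gromov [Gr1]).
* All those of dimension at most three (Jørgensen–Lang [JL], building on Fujiwara–Papasoglu [FP]). Papasoglu–Swenson [PS] recently extended this to CAT(0) 3-manifolds.

Lang, Stadler and Urech [LSU] record as open whether every Hadamard manifold has finite Nagata dimension. To my knowledge, finite asymptotic dimension and coarse embeddability were open as well.

Singular CAT(0) spaces can contain expanders and have infinite asymptotic dimension; see [Gr2, Ko, St]. But Hadamard manifolds contain no expanders, as one sees by applying the logarithm map at a barycentre [Gr2].

**Theorem A.** *For every $n\ge4$ there is a Hadamard $n$-manifold $M$ with $\sec\le-1$ that contains a uniformly discrete subset of bounded geometry with no coarse embedding into Hilbert space, or into any $L^p$ with $1\le p<\infty$.*

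*In particular, $M$ has infinite asymptotic dimension. Moreover, if $\varphi$ is nondecreasing and $\varphi\circ d_M$ has negative type, then $\varphi$ is bounded.*

**Theorem B.** *For every $n\ge4$ there is a Hadamard $n$-manifold with $-1\le\sec\le0$ that contains a uniformly discrete subset with no quasisymmetric embedding into Hilbert space.*

*Its Nagata dimension and its asymptotic Nagata dimension are infinite. No power $d^\alpha$, $\alpha>0$, of its distance is within constant factors of a kernel of negative type.*

By the results above, neither theorem holds for $n\le3$, and the curvature in Theorem A cannot be bounded below. We do not decide whether coarse embeddability can fail when $-1\le\sec\le0$, or in the presence of a cocompact group action.

**Outline.** Starting from the Euclidean plane, we repeatedly double along convex sets. This produces CAT(0) 2-complexes with only a few kinds of singularities (§3). They contain graphs with very short edges and many cycles. One further, twisted, doubling yields an obstruction to Hilbert embeddings (§4), similar to the relative expanders of Arzhantseva–Tessera [AT]. The main geometric step (§5) approximates all these complexes by convex, negatively curved 4-manifolds. The dimension stays four however many doublings are made. In §6 we assemble the pieces.

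## 2. Standard tools

We use Reshetnyak's gluing theorem and the Cartan–Hadamard theorem. We also use that a connected, locally convex subcomplex of a CAT(0) complex is convex. See [BH, II.4 and II.11].

**Short loops.** Let $X$ be a compact, locally CAT($k$) length space, with $k>0$. If $X$ is not CAT($k$), it contains an isometrically embedded circle of length less than $2\pi/\sqrt k$ [BH, II.4.16]. A closed geodesic in $X$ cannot be contracted through loops of length less than $2\pi/\sqrt k$. This is Bowditch's form [Bo] of Klingenberg's homotopy lemma.

**Conformal changes.** If $g'=e^{2\psi}g$, then for every tangent 2-plane $\Pi$,
$$e^{2\psi}\sec_{g'}(\Pi)=\sec_g(\Pi)-\operatorname{tr}_\Pi\operatorname{Hess}\psi-|(\nabla\psi)^{\perp}|^2. \tag{1}$$
Here $\perp$ denotes the component orthogonal to $\Pi$. The second fundamental form of a boundary with outer normal $\nu$ becomes $e^\psi(\mathrm{II}+\partial_\nu\psi\cdot g)$. Our sign convention is that $\mathrm{II}>0$ means strictly convex.

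**Warping** (cf. [BO]). The metric $g_B+\phi(b,s)^2ds^2$ has $\sec\le0$ if $\sec_B\le0$ and each $\phi(\cdot,s)$ is positive and convex.

**Smoothing** (Greene–Wu [GW]). Suppose a Lipschitz function satisfies $f''\ge-a$ along unit speed geodesics, in the distributional sense. If $a'>a$, then on compact sets $f$ is a uniform limit of smooth functions with Hessian at least $-a'g$.

## 3. Admissible complexes

Let $T$ be the tripod, that is, three half-lines ("legs") joined at their origins. Choose one leg as the *stem*. The associated *height* $t:T\to\mathbb R$ is minus the distance to the origin on the stem, and plus that distance on the other two legs. It is convex.

For $0\le\beta<1$, let $X_\beta$ be $T\times T$, with heights $t_1,t_2$ and the piecewise flat metric
$$q_\beta(dt_1,dt_2)=\frac{dt_1^2-2\beta\,dt_1dt_2+dt_2^2}{1-\beta^2}=dt_1^2+\frac{(dt_2-\beta\,dt_1)^2}{1-\beta^2}. \tag{2}$$

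An *admissible complex* is a complete CAT(0) space $Y$, with a locally finite triangulation by Euclidean triangles, that is locally isometric to the following models:

1. the plane;
2. the double of the plane along a convex sector of angle in $(0,\pi]$, which for angle $\pi$ is $\mathbb R\times T$;
3. the spaces $X_\beta$.

We also require the *singular set*, where $Y$ is not locally the plane, to be compact.

A compact convex set $C\subset Y$ is *good* if it is a finite union of nondegenerate triangles and satisfies the following condition. Near each singular point of its frontier $\partial C$, the pair $(Y,C)$ is isometric to
$$(\mathbb R\times T,\ \{s+\mu t\le0\})$$
for some $\mu\ge0$ and some choice of stem.

Let $C$ be good and put $D=\overline{Y\setminus C}$. Given a two-sheeted covering $\widetilde D\to D$, attach $\widetilde D$ to $C$ by the covering map over $\partial C$. Call the resulting length space a *twisted double* of $Y$. The trivial covering gives the ordinary double $Y\cup_CY$.

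**Lemma 3.1.** *Every twisted double $Y'$ is admissible. The projection $Y'\to Y$ is 1-Lipschitz and preserves distances to points of $C$. The two lifts of a point $x\notin C$ are at distance $2\operatorname{dist}(x,C)$.*

*Proof.* Locally $Y'$ is an ordinary double along a convex set, so it is locally CAT(0). The geodesic deformation retraction of $Y$ onto $C$ lifts to $Y'$. Hence $Y'$ is contractible, and therefore CAT(0).

A regular point of $\partial C$ produces model 2. At a singular point of $\partial C$, put
$$t_1=t,\qquad t_2=\frac{s+\mu t}{\sqrt{1+\mu^2}},\qquad\beta=\frac{\mu}{\sqrt{1+\mu^2}}.$$
Then $ds^2+dt^2=q_\beta(dt_1,dt_2)$. Doubling along $\{t_2\le0\}$ turns the $t_2$-line into a tripod and produces $X_\beta$. Thus $Y'$ is admissible.

The projection preserves lengths, and geodesics to points of $C$ lift. A geodesic between the two lifts of $x$ must meet $C$, since otherwise it would project to a geodesic loop in $Y$. The distance statements follow. ∎

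**Lemma 3.2.** *Let $F$ be a continuous, proper, strictly convex function on an admissible complex, and let $\min F<c_1<c_2$. There is a good set $C$ with $\{F\le c_1\}\subset C\subset\{F\le c_2\}$.*

*Proof.* Choose $c\in(c_1,c_2)$ that is not the minimum of $F$ on any simplex, including the vertices. Put $C_0=\{F\le c\}$. In each triangle $\Delta$ meeting $C_0$, choose a convex polygon in $C_0\cap\Delta$ that has nonempty interior and contains both $C_0\cap\partial\Delta$ and $\{F\le c_1\}\cap\Delta$. Let $C_1$ be the union of these polygons.

The set $C_1$ has the same trace on the 1-skeleton as $C_0$, so it is connected. Points of the 1-skeleton with $F<c$ are interior to $C_1$. It remains to examine the finitely many points $z$ of the 1-skeleton with $F(z)=c$.

Such a point lies inside an edge with two or three adjacent triangles. Use a coordinate $s$ along the edge, with $s(z)=0$, and let $h$ be the distance to the edge. In the $i$-th triangle, $C_1$ is $\{s\le a_ih\}$ near $z$. For small $h>0$, the points $(a_ih,h)$ and $(a_jh,h)$ in two different triangles have their midpoint on the edge. There $F<c$, by strict convexity. Hence $a_i+a_j<0$, and $C_1$ is locally convex at $z$.

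Suppose there are three triangles, with $a_1\ge a_2\ge a_3$. Choose
$$\max(a_1,0)<\mu<-a_2,$$
and make the first triangle the stem. On $C_1$ near $z$, the convex function $s+\mu t$ is at most a negative constant times the distance to $z$. For small $\delta>0$, remove the small cap $\{s+\mu t>-\delta\}$ at $z$.

These removals preserve connectedness and local convexity, and do not meet $\{F\le c_1\}$. The remaining set is good. ∎

## 4. An obstruction inside admissible complexes

Fix an integer $m\ge10$. Let $G=(V,E)$ be a finite connected graph with combinatorial distance $d_G$. Let $\operatorname{Cone}(G)$ be the cone with apex $o$ made of one Euclidean sector of radius $1$ and angle $\pi/m$ for each edge. We view $V$ as a subset of its unit sphere. For $x,y\in V$,
$$d(x,y)=2\sin\Big(\frac{\pi}{2m}\min\{d_G(x,y),m\}\Big). \tag{3}$$

Call $G$ *realizable* if for every $\delta>0$ there are an admissible complex $Y$ and a map $\phi:\operatorname{Cone}(G)\to Y$ such that:

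* $\phi$ changes distances by at most $\delta$;
* the image of $\phi$ is a $\delta$-dense subset of the closed unit ball about $\phi(o)$.

We also write $o$ for $\phi(o)$. The cycle with $2m$ edges is realizable, since its cone is a flat disc.

**Lemma 4.1.** *Suppose $G$ is realizable and $A\subset V$ is nonempty, with pairwise $d_G$-distances at least $m$. Then the double $G\cup_AG$ is realizable.*

*Proof.* Take $Y,\phi$ with small error $\delta$, and put $r=1-\delta$. By (3), the closed $r$-balls about the points $\phi(a)$, $a\in A$, are disjoint. Define
$$F(x)=(1+\delta)\,d(o,x)^2-\sum_{a\in A}\big(r-d(\phi(a),x)\big)_+^2 .$$

Along a unit speed geodesic, $d(o,\cdot)^2$ has distributional second derivative at least $2$. The function $v\mapsto-(r-v)_+^2$ is nondecreasing, with second derivative at least $-2$. Its composition with the convex 1-Lipschitz function $d(\phi(a),\cdot)$ therefore also has second derivative at least $-2$. Locally at most one summand is nonzero. Hence $F$ is strictly convex.

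We have $r\le d(o,\phi(a))\le1$, so $F(o)=0$. At distance $v$ from $o$ on $[o,\phi(a)]$,
$$F\le(1+\delta)v^2-(v-\delta)_+^2\le3\delta.$$
Conversely, suppose $F(x)\le4\delta$. Then either $d(o,x)\le2\sqrt\delta$, or for some $a\in A$,
$$d(o,x)+d(x,\phi(a))\le d(o,\phi(a))+2\sqrt\delta.$$
By CAT(0) comparison, $x$ is within $O(\delta^{1/4})$ of one of the segments $[o,\phi(a)]$.

Choose a good set $C$ between $\{F\le3\delta\}$ and $\{F\le4\delta\}$. Put $J=\bigcup_{a\in A}[o,a]\subset\operatorname{Cone}(G)$. By the estimates above and CAT(0) comparison, the Hausdorff distance between $C$ and $\phi(J)$ tends to zero with $\delta$.

Now $\operatorname{Cone}(G\cup_AG)$ is the double of $\operatorname{Cone}(G)$ along $J$. In a double, distances within one copy are unchanged. The distance between points in opposite copies is $\min_z\big(d(x,z)+d(z,y)\big)$, where $z$ ranges over the gluing set. So applying $\phi$ to both copies, and choosing the first copy on $J$, gives the required maps into $Y\cup_CY$. ∎

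**Lemma 4.2.** *There is a realizable graph $G=(V,E)$ with all degrees in $\{2,4\}$ and $|V|\le\frac23|E|$.*

*Proof.* Start with the $2m$-cycle. Let $n_2$ be the number of vertices of degree two, and take a maximal $m$-separated set $A$ of such vertices. Then $|A|\ge4^{-m}n_2$.

Doubling along $A$ doubles $|E|$, replaces $n_2$ by $2(n_2-|A|)$, and keeps all degrees in $\{2,4\}$. Thus $n_2/|E|$ is multiplied by at most $1-4^{-m}$. After finitely many steps $n_2\le|E|/3$. Finally, $|V|=(|E|+n_2)/2$. ∎

Fix this graph. A signing $\sigma:E\to\{\pm1\}$ defines a 2-lift $\widetilde G$, as in [BL]. Its vertex set is $\widetilde V=V\times\{\pm1\}$, and $(x,a)$ is adjacent to $(y,\sigma(xy)a)$ for $xy\in E$. For $p=(x,a)$ write $p^*=(x,-a)$.

**Lemma 4.3.** *There is a signing such that, for every map $f$ from $\widetilde V$ to Hilbert space, some adjacent vertices $p,q$ satisfy*
$$\|f(p)-f(p^*)\|\le20\,\|f(p)-f(q)\|. \tag{4}$$

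*Proof.* There are at most $2^{|V|}$ signings of the form $xy\mapsto a(x)a(y)$ with $a:V\to\{\pm1\}$. The binary entropy of $1/20$ is less than $1/3$. So fewer than $2^{|V|+|E|/3}\le2^{|E|}$ signings differ from one of these on at most $|E|/20$ edges. Choose any other signing $\sigma$.

Suppose (4) fails for all adjacent pairs, and put $v(x)=f(x,1)-f(x,-1)$. For every edge $xy$,
$$\|v(x)-\sigma(xy)v(y)\|<\|v(x)\|/10.$$
The vectors are therefore nonzero, and the angle between $v(x)$ and $\sigma(xy)v(y)$ is at most $\arcsin(1/10)\le\pi/20$.

We round by a random hyperplane, as in [GoW]. Let $\xi$ be a standard Gaussian vector in the span of the $v(x)$, and put $a(x)=\operatorname{sign}\langle\xi,v(x)\rangle$. Each edge has $\sigma(xy)\ne a(x)a(y)$ with probability at most $1/20$. Some outcome contradicts the choice of $\sigma$. ∎

Fix this signing. An *$m$-configuration* in a metric space consists of a point $o$ and a copy of $\widetilde V$ such that:

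* (C1) $|d(o,p)-1|<1/m$ for all $p$;
* (C2) $d(p,q)<4/m$ for adjacent $p,q$;
* (C3) $d(p,p^*)>1$ for all $p$;
* (C4) $d(p,q)>\min\{d_G(x,y),m\}/m$ whenever $p,q$ lie over distinct $x,y\in V$.

**Proposition 4.4.** *Some admissible complex contains an $m$-configuration.*

*Proof.* Define $\omega:G\to S^1\subset\mathbb C$ to equal $1$ on vertices and positive edges, and to wind once around the circle along each negative edge. Extend it radially to $\operatorname{Cone}(G)\setminus\{o\}$.

Take $Y,\phi$ realizing $G$ with small error $\delta$. Cover $\{1/5\le d(o,\cdot)\le1\}\subset Y$ by finitely many balls $B(\phi(z_j),2\delta)$. Average the values $\omega(z_j)$ with a subordinate partition of unity to obtain a continuous function $\omega_Y$.

Since $\omega$ is uniformly continuous away from $o$, the difference $|\omega_Y(x)-\omega(z)|$ is uniformly small when $\delta$ and $d(x,\phi(z))$ are small. In particular, $\omega_Y$ does not vanish. Extend it outside the unit ball by radial projection.

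By Lemma 3.2 applied to $d(o,\cdot)^2$, there is a good set $C$ between the balls of radii $1/5$ and $1/3$ about $o$. Form the twisted double associated with the covering
$$\widetilde D=\{(x,w)\in D\times\mathbb C:w^2=\omega_Y(x)\}.$$
For $x\in V$, label the two lifts of $\phi(x)$ by the sign of $\operatorname{Re}w$.

For $xy\in E$, the geodesic $[\phi(x),\phi(y)]$ is uniformly close to the image of the chord $[x,y]$, by CAT(0) comparison. Hence it avoids $C$, and along it $\omega_Y$ closely follows the values of $\omega$ on the edge. Its lifts therefore join $(x,a)$ to $(y,\sigma(xy)a)$. Their length is at most $\pi/m+\delta$, which gives (C2) for small $\delta$.

Lemma 3.1 gives (C1) and (C3). Together with (3), it gives (C4). ∎

## 5. Thickening to dimension four

A *block* is a compact, simply connected Riemannian 4-manifold with $\sec<0$ and strictly convex boundary.

**Theorem C.** *Every finite subset of an admissible complex can be mapped into a block with arbitrarily small additive change of distances.*

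We replace each tripod by a tiny ideal hyperbolic triangle whose cusps are tapered to rays. This gives a compact set of varying dimension that is almost convex in a 4-manifold of almost nonpositive curvature. Two conformal changes then turn a thin neighbourhood of that set into a block.

### 5.1. Charts

Round off the tips of the finitely many sectors of angle less than $\pi$ in model 2, keeping the sectors convex. The resulting space, still called $Y$, is homeomorphic to the original and locally CAT(0). Hence it is CAT(0). Distances change by arbitrarily little.

The singular set $\Gamma$ is now covered by finitely many charts of two kinds.

* *Vertex charts* are pairwise disjoint sets $\{|t_1|,|t_2|<R\}\subset X_\beta$.
* *Edge charts* are sets $I\times\{|t|<r\}\subset\mathbb R\times T$ with metric $dt^2+(1+\kappa(s)t)^2ds^2$. Here $\kappa\ge0$ is the curvature of the rounded arc, and the stem is its convex side.

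We arrange that charts overlap only in collars of the ends of the edge charts, and that $\kappa=0$ there. Up to a permutation of legs and a change $s\mapsto\pm s+\text{const}$, transitions between edge charts are the identity. Up to the same changes and an exchange of factors, transitions from vertex charts to edge charts are
$$(p_1,p_2)\longmapsto(s,p)=\Big(\frac{t_2-\beta t_1}{\sqrt{1-\beta^2}},\ p_1\Big), \tag{5}$$
with $p_2$ on a single leg. Take $r$ so small that $r\kappa\le1/4$ and that $|t_2|>2r$ on these overlaps. Stems in overlapping charts need not agree.

Let $K\subset Y$ be a closed ball whose interior contains the given finite set and the closures of all charts. It is a compact CAT(0) space. We shall construct blocks converging to $K$ in the Gromov–Hausdorff sense.

All these data are now fixed. Implied constants below may depend on them, but not on the large parameter $L$.

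### 5.2. A thick tripod

In the upper half-plane $(\mathbb H,g_{\mathbb H})$, let $\Delta$ be the ideal triangle with vertices $-1,1,\infty$. Let $P$ be its open 1-neighbourhood. Consider the Busemann functions
$$b_\infty(z)=\log\frac2{\operatorname{Im}z},\qquad b_a(z)=\log\frac{|z-a|^2}{2\operatorname{Im}z}\quad(a\in\mathbb R).$$
The zero horocycles of $b_{-1},b_1,b_\infty$ are mutually tangent, so the symmetry group $S_3$ of $\Delta$ permutes these three functions. In the cusp $\{b_a<0\}$ at a vertex $a$, write $u=-b_a$.

Fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Define an $S_3$-invariant set $\Sigma\subset\Delta$ by keeping only
$$|\operatorname{Re}z|\le\chi(u-L)$$
in the cusp at $\infty$, and doing the same in the other two cusps.

For $u>L+1$, the set $\Sigma$ consists of three geodesic rays. It is star-shaped about the centre $i\sqrt3$ of $\Delta$. Indeed, both $|\operatorname{Re}z|$ and $\operatorname{Im}z$ are nondecreasing along the geodesic from that centre to a point of $\Delta$ in the cusp at $\infty$.

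For a choice of stem vertex $a$, define a *thick height* $\tau:P\to\mathbb R$ by modifying $b_a$ in the other two cusps. For $a=-1$, in the cusp at $\infty$, set
$$\tau=b_0+\chi(u-L)(b_{-1}-b_0).$$
All other cases are defined by symmetry. Since $b_{-1}-b_0=2\log|1+1/z|$, we have:

**(T1)** $\tau-b_a=O(e^{-L})$ in $C^3(P)$.

**(T2)** For $u>L+1$ in any cusp, $\tau$ is invariant under reflection in the ray of $\Sigma$. It equals $-u$ on the stem ray and $u$ on the other two rays.

We also need local defining functions.

**(T3)** Near each $p\in\Sigma$ we can write $\Sigma=\bigcap_j\{w_j\le0\}$, using at most two smooth functions vanishing at $p$, with $\operatorname{dist}(\cdot,\Sigma)\le\max(0,\max_jw_j)$. At $p$, for each vertex $a$,
$$|\nabla w_j|\le2,\qquad\operatorname{Hess}w_j=O(e^{-L}),\qquad\langle\nabla w_j,\nabla b_a\rangle\ge-O(e^{-L}).$$

To prove (T3), first consider a boundary point outside the regions $u\ge L$. Let $w$ be the hyperbolic sine of the signed distance to the side of $\Delta$ through $p$. Then $\operatorname{Hess}w=w\,g_{\mathbb H}$ vanishes at $p$. The inner product is nonnegative because the ray from $p$ to $a$ stays in $\Delta$.

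For $u\ge L$ in the cusp at $\infty$, use those of the functions
$$w_\pm=\frac{\pm\operatorname{Re}z-\chi(u-L)}{\operatorname{Im}z}$$
that vanish at $p$. Horizontal segments give the distance bound. The function $v=\operatorname{Re}z/\operatorname{Im}z$ satisfies $\operatorname{Hess}v=v\,g_{\mathbb H}$ and $\langle\nabla v,\nabla u\rangle=-v$. At $p$ we have $v=O(e^{-L})$ and $\nabla b_a=\pm\nabla u+O(e^{-L})$. Finally, $\chi(u-L)/\operatorname{Im}z$ is $O(e^{-L})$ in $C^2$ there. This proves (T3).

### 5.3. Thick charts

Put $\varepsilon=L^{-2}$. Replace a vertex chart by the subset $\Sigma\times\Sigma$ of $P\times P$, with the metric
$$\varepsilon^2\big[(g_1-d\tau_1^2)+(g_2-d\tau_2^2)+q_\beta(d\tau_1,d\tau_2)\big]. \tag{6}$$
Here $g_1,g_2$ are the hyperbolic metrics of the factors. Replace an edge chart by the subset $I\times\Sigma$ of $I\times P$, with the metric
$$\varepsilon^2g_{\mathbb H}+(1+\varepsilon\kappa(s)\tau)^2ds^2. \tag{7}$$
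We restrict these *thick charts* to $|\varepsilon\tau_i|<R$ and $|\varepsilon\tau|<r$, respectively. For large $L$, both metrics are uniformly bi-Lipschitz to the corresponding product metrics.

Call a subset $Z$ of a Riemannian manifold *$\eta$-convex* if each point of $Z$ has a neighbourhood in which
$$\operatorname{dist}(\gamma_{xy}(\lambda),Z)\le\eta\,\lambda(1-\lambda)\,d(x,y)^2\qquad(x,y\in Z,\ 0\le\lambda\le1). \tag{8}$$
Here $\gamma_{xy}$ is the short ambient geodesic from $x$ to $y$.

**Lemma 5.1.** *There is a positive $\eta=O(L^4e^{-L})$ such that the metrics (6) and (7) have $\sec<\eta$, and the subsets $\Sigma\times\Sigma$ and $I\times\Sigma$ are $\eta$-convex.*

*Proof.* Divide the metrics by $\varepsilon^2$. First replace each thick height by the corresponding Busemann function. We denote these by $h_1,h_2$ in the vertex case and by $h$ in the edge case.

In horocyclic coordinates, $g_i=dh_i^2+e^{2h_i}d\theta_i^2$. Put $s=(h_2-\beta h_1)/\sqrt{1-\beta^2}$. By (2), the vertex metric is
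$$g_1+ds^2+e^{2h_2}d\theta_2^2,\qquad h_2=\beta h_1+\sqrt{1-\beta^2}\,s.$$
The function $h_2$ has unit gradient on $\mathbb H\times\mathbb R$, and it is convex because $\beta\ge0$. So this metric has $\sec\le0$.

The warped product formulas give
$$\operatorname{Hess}h_2=\beta\operatorname{Hess}_{\mathbb H}h_1+e^{2h_2}d\theta_2^2,\qquad\operatorname{Hess}\theta_2=-2\,dh_2\,d\theta_2.$$
Thus a function $w$ on the second factor satisfies
$$\operatorname{Hess}w=\operatorname{Hess}_{\mathbb H}w+\beta\,\langle\nabla w,\nabla h_2\rangle_{\mathbb H}\,(g_1-dh_1^2). \tag{9}$$
The symmetric formula holds for the first factor.

The edge metric is $g_{\mathbb H}+\phi^2d\bar s^2$, where $\bar s=s/\varepsilon$ and $\phi=1+\varepsilon\kappa(\varepsilon\bar s)h$. It has $\sec\le0$ because $\kappa\ge0$. For a function $w$ on $P$,
$$\operatorname{Hess}w=\operatorname{Hess}_{\mathbb H}w+\varepsilon\kappa\phi\,\langle\nabla w,\nabla h\rangle_{\mathbb H}\,d\bar s^2. \tag{10}$$

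Now restore the thick heights. By (T1), the metrics change by $O(e^{-L})$ in $C^2$, so $\sec\le O(e^{-L})$. By (T3), (9) and (10), each local defining function has Hessian at least $-O(e^{-L})$ at the point under consideration. By continuity, the same holds nearby with a larger constant.

For nearby points $x,y$ of the subset, it follows that
$$w_j(\gamma_{xy}(\lambda))\le O(e^{-L})\,\lambda(1-\lambda)\,d(x,y)^2.$$
The distance bound in (T3) now gives (8) with constant $O(e^{-L})$. Restoring the scale multiplies this constant by $\varepsilon^{-1}$, and curvature by $\varepsilon^{-2}$. ∎

The thick charts fit together exactly. Let $\ell$ be one of the rays $\{u>L+1\}$ of $\Sigma$. By (T2), the hypersurface $P\times\ell$ in (6) is the fixed set of a local isometric reflection. So it is totally geodesic. By (2), its induced metric is
$$\varepsilon^2g_{\mathbb H}+ds^2,\qquad s=\frac{\varepsilon(\tau_2-\beta\tau_1)}{\sqrt{1-\beta^2}}. \tag{11}$$
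This is (7) with $\kappa=0$, a metric independent of the choice of stem. Similarly, $I\times\ell$ and $\ell\times\ell'$ are totally geodesic in (7) and (6). They carry the original flat metrics of $Y$, with $t=\varepsilon\tau$.

Put $\rho=\varepsilon(L+2)$, which tends to zero. For every choice of stem, $\Sigma\cap\{|\varepsilon\tau|>\rho\}$ consists of the three rays $\{u>L+2\}$. Identify these with $\{|t|>\rho\}\subset T$.

We can therefore glue the sets $\Sigma\times\Sigma$, the sets $I\times\Sigma$, and
$$K_\rho=\{x\in K:\operatorname{dist}(x,\Gamma)>\rho\}.$$
We use the transitions of §5.1, with (11) in place of (5), and with permutations of legs acting through $S_3$. The result is a compact metrizable space $Z=Z_L$. It is $K$ with the closed $\rho$-neighbourhood of $\Gamma$ replaced by its thickened version. Lengths agree on overlaps, so $Z$ has a length metric.

**Lemma 5.2.** *The spaces $Z_L$ converge to $K$ in the Gromov–Hausdorff sense. There are $c,c'>0$, independent of $L$, such that loops of length at most $c$ in $Z_L$ contract through loops of length at most $c'$.*

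*Proof.* Map $p\in\Sigma$ to the point of $T$ of height $\varepsilon\tau(p)-\rho$. Use the stem if this height is nonpositive, and the leg corresponding to the ray containing $p$ otherwise. This map is continuous.

It induces maps from the thick charts of $Z$ to slight enlargements of the original charts. These increase lengths by a factor at most $1+o(1)$, because $|d\tau|\le1+o(1)$ and $\rho\to0$. On overlaps they agree with one another, and with the identity of $K_\rho$, up to $O(\rho)$. Choosing one of them at each point, and the identity on $K_\rho$, defines a map $\pi:Z\to K$.

The charts together with $K_\rho$ have a Lebesgue number bounded below independently of $L$. A path of bounded length can thus be cut into boundedly many arcs, each lying in one piece. Therefore
$$d_K(\pi x,\pi y)\le d_Z(x,y)+o(1),$$
uniformly when $d_Z(x,y)$ is bounded.

Conversely, two fixed regular points of $K$ are joined by an almost shortest path that avoids the centres of the vertex charts and crosses $\Gamma$ transversally finitely often. Each crossing can be rerouted in $Z$ at cost $O(\rho)$. So distances converge on every fixed finite $\delta$-net of regular points.

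The set $\Sigma\cap\{|\varepsilon\tau|\le\rho\}$ has scaled intrinsic diameter $O(\rho)$, and the thick charts are uniformly bi-Lipschitz to products. Hence such a net is $O(\delta+\rho)$-dense in $Z$. This proves convergence.

A sufficiently short loop lies in one thick chart or in a convex planar subset of $K_\rho$. In a thick chart, contract each factor using star-shapedness. This increases lengths by a uniformly bounded factor. ∎

### 5.4. An ambient 4-manifold

The next lemma is a local relative of Anderson's construction of negatively curved metrics on vector bundles [An].

**Lemma 5.3.** *Let a compact metrizable space $X$ be the union of open subsets $X'$ and $X''$. Assume the following.*

* *$X'$ is embedded in a Riemannian 4-manifold $W'$, and $X''$ is embedded in a Riemannian manifold $N$ of smaller dimension. Both manifolds have $\sec<\eta$ at the points of these subsets.*
* *A neighbourhood $U$ of $X'\cap X''$ in $N$ is identified isometrically with a totally geodesic submanifold of $W'$, compatibly with the embeddings.*
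* *The normal bundle of $U$ extends to a vector bundle $\mathcal E$ over $N$.*

*Then $X$ embeds in a Riemannian 4-manifold $W$ with $\sec<\eta$ on $X$. Near $X\setminus X''$, the manifold $W$ coincides with $W'$. Near $X''$, it is an open subset of $\mathcal E$ whose zero section is totally geodesic and carries the metric of $N$.*

*Proof.* Shrink $N$ so that $X''$ is closed in it. The normal exponential map transports the metric of $W'$ to a metric $g'$ near the zero section of $\mathcal E|_U$. Let $g''$ be a connection metric on $\mathcal E$.

Choose a compactly supported smooth function $\zeta_0:N\to[0,1]$ equal to $1$ near the compact set $X\setminus X'$. Near $X''$, put
$$g=(1-\zeta_0)g'+\zeta_0g''.$$
Use base indices $a,b$ and a fibre index $\alpha$. Along the zero section, both $g'$ and $g''$ induce the metric of $N$ and satisfy $g_{a\alpha}=0$ and $\partial_\alpha g_{ab}=0$. The same is true of $g$, so the zero section is totally geodesic. In particular, planes tangent to $N$ have curvature less than $\eta$ at points of $X''$.

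Choose a compactly supported smooth $\zeta\ge0$ that is positive on $\operatorname{supp}\zeta_0$. Multiply $g$ by $\exp(2\Lambda\zeta|y|^2)$, where $y$ is the fibre variable. This does not change the 1-jet of the metric along the zero section.

By (1), curvature at points of the zero section does not increase. Where $\zeta>0$, the curvature of every plane not tangent to $N$ decreases to $-\infty$ as $\Lambda\to\infty$. The space of planes over $X''\cap\operatorname{supp}\zeta_0$ is compact, so a large $\Lambda$ gives $\sec<\eta$ on all of $X''$.

Outside $\operatorname{supp}\zeta$ the metric is still $g'$. Glue it there to $W'$. After shrinking the two neighbourhoods around $X$, this gives the required Hausdorff manifold. ∎

**Lemma 5.4.** *The space $Z$ embeds, preserving lengths, as an $\eta$-convex subset of a Riemannian 4-manifold with $\sec<\eta$ on $Z$.*

*Proof.* First let $X$ be $Z$ with the points of $K_\rho$ at distance greater than $r/2$ from $\Gamma$ removed. Take for $W'$ the disjoint union of the vertex manifolds (6), and orient it. Take for $N$ the 3-manifold glued from the edge manifolds (7).

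The overlaps are totally geodesic by (11). Their normal bundle is the restriction of the orientation line bundle of $N$. Apply Lemma 5.3 with that bundle. Its total space is canonically oriented, so we obtain an oriented 4-manifold $W_1$.

Next take $X=Z$, $W'=W_1$, and the flat surface $N=\{\operatorname{dist}(\cdot,\Gamma)>\rho\}\subset Y$. The overlap
$$U=\{\rho<\operatorname{dist}(\cdot,\Gamma)<r/2\}$$
is totally geodesic in $W_1$. It is a surface without closed components, so it is homotopy equivalent to a graph. Rank-two bundles over $U$ are therefore classified by their first Stiefel–Whitney class. Since $W_1$ is oriented, the normal bundle of $U$ is isomorphic to $TU$. Apply Lemma 5.3 again with $\mathcal E=TN$.

Near each of its points, $Z$ now lies in a totally geodesic copy of an open piece of a vertex manifold, an edge manifold, or the flat surface. In the first two cases, (8) follows from Lemma 5.1. In the third it follows from convexity of $K$. ∎

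### 5.5. From almost convex sets to blocks

**Lemma 5.5.** *Let $0<\eta\le1$. Let $Z$ be a compact $\eta$-convex subset of a Riemannian manifold $(W,g)$ with $\sec<\eta$ on $Z$. For all small $\delta>0$ there are a compact smooth domain $\Omega\supset Z$ and a metric $g'=(1+O(\delta))g$ on it such that:*

* *$\partial\Omega$ is strictly convex and $\sec_{g'}\le200\eta$;*
* *$\Omega$ deformation retracts onto $Z$ through maps that move points by $O(\delta)$ and increase lengths by a factor at most $1+O(\delta)$.*

*Here the implied constants may depend on $W$ and $Z$.*

*Proof.* Put $f=\operatorname{dist}(\cdot,Z)$. By compactness, (8) holds for all sufficiently close pairs in $Z$.

We use the following consequence of the second variation formula. Consider two nearby geodesics close to $Z$, parametrized on $[0,1]$ and of lengths at most $l$. Their distance $D(\lambda)$ satisfies
$$D''\ge-O(l^2)D \tag{12}$$
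in the distributional sense.

Let $f(p),f(q)<\delta$ and $d(p,q)\le\delta$. Let $x,y\in Z$ be nearest points to $p,q$. By (8),
$$d(p,\gamma_{xy}(\lambda))\ge d(p,x)-\eta\lambda\,d(x,y)^2.$$
Differentiating at zero gives
$$\langle\log_xp,\log_xy\rangle\le\eta\delta\,d(x,y)^2,$$
and the same argument applies at $y$. For the geodesics $[x,p]$ and $[y,q]$, we conclude that $D'(0)\ge-2\eta\delta D(0)$. With (12), this yields
$$D(\lambda)\le(1+O(\delta))\,d(p,q)\qquad(0\le\lambda\le1). \tag{13}$$
So nearest points are unique, and moving towards them has the stated Lipschitz bound.

Now apply (12) to $[p,q]$ and $[x,y]$, and use (8) at the midpoint of $[x,y]$. The midpoint $z$ of $[p,q]$ satisfies
$$f(z)\le\frac{f(p)+f(q)}2+\Big(\frac\eta4+O(\delta)\Big)d(p,q)^2.$$
For small $\delta$, it follows that $f''\ge-3\eta$ along unit speed geodesics in $\{f<\delta\}$. By Greene–Wu smoothing, there is a smooth $\tilde f$ on $\{f\le0.9\delta\}$ with
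$$|\tilde f-f|\le\delta/100,\qquad\operatorname{Hess}\tilde f\ge-4\eta g.$$

On a shortest segment from $Z$, at distance $v\ge\delta/4$ from $Z$, the outward derivative of $\tilde f$ is at least
$$1-\frac{\delta}{50v}-2\eta v\ge\frac12.$$
Hence $\Omega=\{\tilde f\le\delta/2\}$ is a smooth compact domain, and the deformation retraction preserves it. Its boundary has $\mathrm{II}\ge-8\eta g$.

Put $g'=e^{2\psi}g$ with $\psi=20\eta\tilde f$. Since $\partial_\nu\psi\ge10\eta$, the boundary becomes strictly convex. By (1),
$$\sec_{g'}\le e^{-2\psi}(\eta+160\eta^2)\le200\eta.\qquad∎$$

*Proof of Theorem C.* Apply Lemma 5.5 to $Z_L$, choosing $\delta$ sufficiently small in terms of $L$. We obtain compact 4-manifolds $\Omega_L$ with strictly convex boundary and $\sec\le k_L:=200\eta$, where $k_L\to0$. They are locally CAT($k_L$). By Lemma 5.2, they converge to $K$, and their loops below a fixed length contract through loops of uniformly bounded length.

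We claim that $\Omega_L$ is CAT($k_L$) for large $L$. Otherwise infinitely many of them contain isometrically embedded circles. These have bounded lengths, because the diameters are bounded. The lengths cannot tend to zero along a subsequence, by the short-loop theorem of §2. So a subsequence converges to an isometrically embedded circle in $K$. This is impossible in a CAT(0) space.

For large $L$ we also have $\operatorname{diam}\Omega_L<\pi/(4\sqrt{k_L})$. Thus geodesics are unique and have no conjugate points, and $\Omega_L$ is contractible. For an interior point $o$, the function $h=d(o,\cdot)^2$ is smooth. Its Hessian is at least the metric, by comparison, and $\partial_\nu h\ge0$ on the boundary.

Multiply the metric by $e^{2k_Lh}$. The boundary remains strictly convex. By (1), the new curvature is at most $e^{-2k_Lh}(k_L-2k_L)<0$. The conformal factors tend uniformly to $1$, so these blocks converge to $K$. ∎

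Conditions (C1)–(C4) are strict inequalities on a finite set. Proposition 4.4 and Theorem C therefore give the following.

**Corollary 5.6.** *For every $m\ge10$, some block $B_m$ contains an $m$-configuration.*

## 6. Assembling the manifolds

Call a manifold *asymptotically hyperbolic* if it is the interior of a compact manifold and its metric has the form $\bar g/x^2$. Here $\bar g$ is a metric smooth up to the boundary, $x$ is a boundary defining function, and $|dx|_{\bar g}=1$ on the boundary. Such metrics are complete. By (1),
$$\sec_{\bar g/x^2}(\Pi)=x^2\sec_{\bar g}(\Pi)+x\operatorname{tr}_\Pi\operatorname{Hess}_{\bar g}x-|dx|_{\bar g}^2. \tag{14}$$

**Lemma 6.1.** *There is an absolute constant $C_0$ with the following property. For every block $B$ and all large $\Lambda$, the rescaled block $\Lambda B$ is a convex subset of an asymptotically hyperbolic Hadamard 4-manifold with $-C_0\le\sec<0$.*

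*Proof.* Extend the metric of $B$ to a collar, rescale, and let $f$ be the distance from $\Lambda B$. For large $\Lambda$, the collar contains $\{0<f\le2\}$. On this set the curvature is negative and $f$ is smooth and convex. Moreover, the curvature on $\{f\le2\}$ and $\operatorname{Hess}f$ on the collar tend uniformly to zero as $\Lambda\to\infty$.

Fix a smooth, convex, nondecreasing function $\psi:[0,2)\to[0,\infty)$ that vanishes on $[0,1/2]$ and equals $-\log(2-v)$ for $v\ge3/2$. Multiply the metric on $\{f<2\}$ by $e^{2\psi(f)}$.

The result is asymptotically hyperbolic, with $x=2-f$. Formula (1) shows that it is negatively curved. It also gives an absolute lower curvature bound, since $e^{-2\psi}(\psi'+\psi'^2+\psi'')$ is bounded. ∎

The next construction is a boundary connected sum, as in [MP].

**Lemma 6.2.** *Let $S_m$ be finite subsets of asymptotically hyperbolic Hadamard 4-manifolds $N_m$. There is a Hadamard 4-manifold containing isometric copies of all the $S_m$, with $\operatorname{dist}(S_m,S_{m'})\ge m+m'$ for $m\ne m'$. Each of its sectional curvatures either occurs in some $N_m$ or lies in $[-2,-1/2]$.*

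*Proof.* At a boundary point of $N_m$, choose coordinates $(x,y_1,y_2,y_3)$ in which $\bar g$ is Euclidean at the origin. Using a dilated fixed cutoff function, make $\bar g$ exactly Euclidean on the coordinate half-ball of radius $\delta$. Leave it unchanged outside radius $2\delta$.

Dilate the coordinates by $1/\delta$. As $\delta\to0$, the coefficients of the modified $\bar g$ converge smoothly to the Euclidean ones on the half-ball of radius $3$. By (14), the curvature in the modified region tends uniformly to $-1$. For small $\delta$, this region misses all geodesics between points of $S_m$. The modified manifold is still Hadamard, so distances in $S_m$ are unchanged.

Remove the open coordinate half-ball of radius $\delta/2$, which is a hyperbolic half-space. What remains is convex. Its boundary is a totally geodesic $\mathbb H^3$, near which the metric is exactly hyperbolic.

Choose half-spaces $H_m\subset\mathbb H^4$ with $\operatorname{dist}(H_m,H_{m'})\ge m+m'$. Replace each $H_m$ by the remaining part of $N_m$. The resulting manifold is smooth, complete and simply connected, and each inserted piece is convex. ∎

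### Proof of Theorem A

By Corollary 5.6 and Lemma 6.1, after scaling back, some Hadamard 4-manifold $(N,g)$ contains an $m$-configuration. Put $r=d(o,\cdot)$ and $a=1+2/m$. On the ball $\{r<a\}$, take the metric
$$g'=\Big(\frac{2a}{a^2-r^2}\Big)^2g.$$
It is asymptotically hyperbolic. Since $|\nabla r|=1$ and $\operatorname{Hess}r^2\ge2g$, formula (1) bounds its curvature above by that of the Poincaré ball. Thus $\sec_{g'}\le-1$.

The factor multiplying lengths lies between $1/(a-r)$ and $2/(a-r)$. By (C1) and convexity of balls, the $g$-geodesics between configuration points stay in $\{a-r\ge1/m\}$. So (C2) gives
$$d'(p,q)\le8\qquad\text{for adjacent }p,q. \tag{15}$$

At every point of $\widetilde V$ we have $a-r\le3/m$. Integrating along an arbitrary path from $p$ to $q$ gives
$$d'(p,q)\ge\int_0^{d(p,q)}\frac{dv}{3/m+v}=\log\Big(1+\frac m3\,d(p,q)\Big). \tag{16}$$
In particular, (C3) gives $d'(p,p^*)\ge\log(1+m/3)$.

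Apply Lemma 6.2 to the sets $S_m=(\widetilde V,d')$, for $m\ge10$. We obtain a Hadamard 4-manifold $M$ with $\sec\le-1/2$ containing $S=\bigcup_mS_m$.

By (C3), (C4) and (16), the set $S$ is uniformly discrete. To check bounded geometry, fix $s$. If $m>3e^s$, points of $S_m$ at distance at most $s$ lie over vertices at $d_G$-distance at most $3e^s$. The graphs have degree at most four, and only finitely many $m$ remain. Since the sets $S_m$ move apart, $S$ has bounded geometry.

Suppose $f$ is a coarse embedding of $S$ into Hilbert space. Lemma 4.3, (15) and (16) give
$$\rho_-\big(\log(1+m/3)\big)\le20\,\rho_+(8)$$
for every $m$. This is impossible.

Suppose instead that $f$ is a coarse embedding into $L^p$. On $S_m$, let $v(x)$ be the unit vector in the direction of $f(x,1)-f(x,-1)$. By (15) and (16),
$$\max_{xy\in E}\|v(x)-\sigma(xy)v(y)\|_p\longrightarrow0\qquad(m\to\infty).$$
The Mazur map $\mathcal M(v)=\operatorname{sign}(v)|v|^{p/2}$, from the unit sphere of $L^p$ to that of $L^2$, is odd and uniformly continuous. So the map $(x,\pm1)\mapsto\pm\mathcal M(v(x))$ contradicts Lemma 4.3 for large $m$.

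Rescale $M$ so that $\sec\le-1$. To raise the dimension by one, use $dv^2+\cosh^2(v)\,g_M$ on $\mathbb R\times M$. This metric is complete, has $\sec\le-1$, and contains $M$ as a convex subset. Iteration gives every $n\ge4$.

If $M$ had finite asymptotic dimension, so would $S$, and $S$ would coarsely embed into Hilbert space by [HR, Yu]. Finally, if $\varphi(d_M(x,y))=\|f(x)-f(y)\|^2$ with $\varphi$ nondecreasing and unbounded, then $f$ would be a coarse embedding. ∎

### Proof of Theorem B

Apply Lemma 6.1 to $B_m$, with a scale $\Lambda_m\ge m$. Then apply Lemma 6.2 to the rescaled copies $S_m$ of $\widetilde V$. This gives a Hadamard 4-manifold of bounded curvature in which $S=\bigcup_mS_m$ is uniformly discrete. Rescale it so that $-1\le\sec\le0$, and take its product with $\mathbb R^{n-4}$.

For adjacent $p,q\in S_m$, conditions (C2) and (C3) give $d(p,q)/d(p,p^*)<4/m$. A quasisymmetric embedding $f$ of $S$ into Hilbert space would therefore satisfy
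$$\frac{\|f(p)-f(q)\|}{\|f(p)-f(p^*)\|}\le\vartheta(4/m)$$
for a fixed homeomorphism $\vartheta$ of $[0,\infty)$. For large $m$ this contradicts Lemma 4.3. A map with $\|f(x)-f(y)\|^2$ comparable to $d(x,y)^\alpha$ is quasisymmetric, so no such map exists.

A space of finite Nagata dimension embeds quasisymmetrically into a finite product of metric trees [LS]. The $\ell^1$ metric on such a product has negative type, so the product embeds quasisymmetrically into Hilbert space. Hence $S$ has infinite Nagata dimension. Since $S$ is uniformly discrete, its asymptotic Nagata dimension is infinite too. Both conclusions pass to the ambient manifold. ∎
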